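\documentclass{amsart}
\usepackage{amssymb}
\newcommand\RR{\mathbb{R}}
\newcommand\HH{\mathbb{H}}
\newcommand\cH{\mathcal{H}}
\newcommand\cP{\mathcal{P}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\cN{\mathcal{N}}
\newcommand\cB{\mathcal{B}}
\newcommand\bX{\overline{X}}
\newcommand\pa{\partial}
\newcommand\ep{\epsilon}
\newcommand\FP{\operatorname*{FP}}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\Str{\operatorname{Str}}
\newcommand\rk{\operatorname{rk}}
\newcommand\re{\operatorname{Re}}
\newcommand\im{\operatorname{Im}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}

\begin{document}
\title[Torsion of asymptotically hyperbolic spaces]{A Cheeger--M\"uller
theorem for asymptotically hyperbolic spaces}
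\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the renormalized analytic torsion of an odd dimensional
asymptotically hyperbolic space. Up to a universal local counterterm, it is the
Reidemeister torsion of the compactification divided by the half-torsion of the
conformal boundary. No evenness, non-trapping or acyclicity is assumed, and
Poincar\'e--Einstein metrics are included. The continuous spectrum reaches zero
in the two middle degrees. We deal with this by working with the projection onto
the graph of $d$, which obeys weighted estimates uniformly down to zero energy.
\end{abstract}

\maketitle

\section{Introduction}
Let $(X,g)$ be a connected, oriented, asymptotically hyperbolic manifold of
dimension $n=2m+1\geq3$. Thus $X$ is the interior of a compact manifold $\bX$
with boundary $Y$, and on a collar of $Y$
$$
g=\frac{dx^2+h(x)}{x^2},
$$
with $h(x)$ a family of metrics on $Y$ which is smooth up to $x=0$. Put
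$h_0=h(0)$. All forms and cohomology groups have coefficients in a flat unitary
bundle $F$ over $\bX$. We write $\Delta_k$ and $\Delta_k^Y$ for the Laplacians
on $k$-forms of $g$ and $h_0$, and $\cH^k$ and $\cH^k_Y$ for their $L^2$
kernels.

For even metrics, Vasy \cite{Vasy} continued the coexact and exact parts of the
resolvent of $\Delta_k$ through the continuous spectrum, which begins at
$(m-k)^2$ and $(m-k+1)^2$ respectively. He left the finer analysis at zero
energy open. Our subject is the principal zero energy invariant of these
operators, the analytic torsion.

For $z>0$ let $\zeta_k(s,z;p)$ be the pointwise trace of the kernel of
$(\Delta_k+z)^{-s}$ at $(p,p)$, continued in $s$. Define
\begin{align*}
\log\det(\Delta_k+z)&=-\FP_{c\to0}\int_{x>c}\pa_s\zeta_k(0,z;p)\,dg(p),\\
T(z)&=\prod_k\big(z^{-\dim\cH^k}\det(\Delta_k+z)\big)^{(-1)^{k+1}k/2}.
\end{align*}
Here $\FP$ is the constant term of an expansion in negative powers of $c$ and
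$\log c$ with remainder $o(1)$. Its existence is part of what we prove. On a
closed manifold $T(z)$ tends to the Ray--Singer torsion as $z\to0$. Our result
is

\begin{thm}\label{thm:main}
For each $m$ there are local invariants $I_z$, $z>0$, of order $2m$, such that
for every $(X,g,F)$ as above
\begin{multline}\label{eq:main}
\lim_{z\to0}\Big(\log T(z)-\rk F\int_YI_z\,dh_0\Big)\\
=\log\tau-\frac12\sum_{k<m}(-1)^k(m-k)\log{\det}'\Delta^Y_k,
\end{multline}
where $\tau$ is the Reidemeister torsion of $(\bX,Y;F)$.
\end{thm}

A {\em local invariant of order $2m$} is a universal scalar polynomial in the
curvature of $h_0$, the tensors $\pa_x^ih(0)$ and their covariant derivatives,
with $2m$ derivatives in all. These form a finite dimensional space. The
function ${\det}'$ is the zeta regularized product of the nonzero eigenvalues.

To define $\tau$ we need volume elements on $H^k(\bX,Y)$. One has
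\begin{equation}\label{eq:hodge}
\cH^k\cong H^k(\bX,Y)\quad(k\leq m),\qquad \cH^k\cong H^k(\bX)\quad(k>m),
\end{equation}
see \cite{Mazzeo,Yeganefar}; a proof is included below. For $k\leq m$ we use the
$L^2$ inner product of $\cH^k$. For $k>m$ let $L^k\subset\cH^k_Y$ be the image
of $H^k(\bX)$. We use the exact sequence
\begin{equation}\label{eq:les}
0\to\cH_Y^{k-1}/L^{k-1}\xrightarrow{\ \pa\ }H^k(\bX,Y)\to\cH^k\to L^k\to0
\end{equation}
and the $L^2$ inner products on its other three terms. Our convention is that if
$G_k$ is the Gram determinant of a fixed basis of $H^k(\bX,Y)$, then $\tau^2$ is
a topological constant times $\prod_kG_k^{(-1)^k}$.

We denote the last sum in \eqref{eq:main}, with its factor $\frac12$, by
$\log T_{1/2}$. Up to normalization this is the half-torsion of $Y$, whose
conformal variation was studied by Branson \cite{Branson}. It is not local: for
$m=1$ it is $\frac12\log{\det}'\Delta^Y_0$. Thus \eqref{eq:main} reads
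$T=\tau/T_{1/2}$, modulo a local term. For Einstein metrics it is a holographic
formula for the half-torsion.

\begin{cor}\label{cor:main}
Formula \eqref{eq:main} holds for Poincar\'e--Einstein metrics with smooth
conformal infinity, and $I_z$ is then a Riemannian invariant of $h_0$ alone. In
particular, two Einstein fillings of the same $(Y,h_0,F|_Y)$ satisfy
$T_1(z)/T_2(z)\to\tau_1/\tau_2$. If $n=3$, no subtraction is needed, and with a
universal constant $c_0$,
$$
\lim_{z\to0}T(z)=e^{c_0\rk F\,\chi(Y)}\,\tau\,({\det}'\Delta_0^Y)^{-1/2}.
$$
\end{cor}

We do not compute $I_z$. Nor do we determine its behavior as $z\to0$, apart from
the last case of the corollary. The content of the theorem is that one family of
counterterms serves for all $X$, $g$ and $F$.

On closed manifolds the equality of the two torsions was conjectured by Ray and
Singer \cite{RS} and proved by Cheeger \cite{Cheeger} and M\"uller
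\cite{Muller}. We use its extension to compact manifolds with boundary by
Br\"uning and Ma \cite{BM1,BM2}. There are versions for cylindrical ends
\cite{Hassell}, fibered cusps \cite{ARS} and cones \cite{Ludwig}. Determinants
of the cross section appear in the last two settings as well, see also
\cite{MV}. On asymptotically hyperbolic spaces, Albin \cite{Albin} studied
renormalized heat traces. In constant curvature, the eta invariant was treated
by Guillarmou, Moroianu and Park \cite{GMP}, and a regularized torsion was
recently studied by Lee \cite{Lee}. We know of no earlier Cheeger--M\"uller
theorem for general asymptotically hyperbolic metrics.

There is a classical comparison. For a hyperbolic handlebody with trivial $F$
one finds $\tau^2=\operatorname{Area}(Y)\det\im\Omega$, with $\Omega$ the period
matrix. So $\tau^{-2}{\det}'\Delta_0^Y$ is exactly the quantity in Zograf's
factorization formula \cite{MT}.

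In Section~\ref{sec:warped} we treat ends with $h(x)=h_0$. We use a gluing
formula in the spirit of \cite{BFK,Carron}, but for the operator $\delta d+z$
instead of the Laplacian. Its Dirichlet-to-Neumann forms can be compared with
each other uniformly as $z\to0$, so no low energy expansion of the resolvent of
$X$ is needed. In Section~\ref{sec:general} we deform a general metric to such
a model. The expansions at $Y$ which justify both steps are proved in
Section~\ref{sec:analysis}.

\section{Warped ends and their truncations}\label{sec:warped}
Put $\Theta(z)=-\frac12\sum_k(-1)^kk\log\det(\Delta_k+z)$. We write $f\equiv f'$
if $f-f'=\rk F\int_YI\,dh_0$, where $I$ is a local invariant of order $2m$
depending only on $m$ and $z$. The coefficients of such a functional can be
recovered from finitely many examples. Hence {\em a relation $f\equiv f'$
between real analytic functions of $z>0$ holds for all $z$ once it holds for
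large $z$}.

We recall two facts about a compact $n$-manifold $Z$ with relative boundary
conditions. Let $\Theta_Z$ be defined by zeta determinants. For a family of
metrics $g_u$, define the bundle endomorphism $\alpha$ by
$\pa_u\langle\cdot,\cdot\rangle_{L^2}=\langle\alpha\cdot,\cdot\rangle_{L^2}$.
If $N$ is the form degree, then
$\pa_u\Str(Ne^{-t\Delta})=t\pa_t\Str(\alpha e^{-t\Delta})$, see \cite{RS,BM1}.
Therefore
\begin{equation}\label{eq:var}
\begin{gathered}
\pa_u\Theta_Z(z)=\tfrac12S_Z(z)+\int_{\pa Z}(\text{local}),\\
S_Z(z)=z\FP_{s=0}\int_0^\infty t^se^{-tz}\Str(\alpha e^{-t\Delta})\,dt.
\end{gathered}
\end{equation}
The boundary integrand is a polynomial in $z$ made of heat coefficients. There
is no interior term, because $n$ is odd. The second fact is the
Cheeger--M\"uller theorem of \cite{BM2}: as $z\to0$,
\begin{equation}\label{eq:CM}
\Theta_Z(z)=\log\tau_Z+\cB(\pa Z)
-\tfrac12\sum_k(-1)^kk\dim H^k(Z,\pa Z)\log z+o(1).
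\end{equation}
Here $\tau_Z$ is taken with the $L^2$ metric on $H^*(Z,\pa Z)$, and $\cB$ is
$\rk F$ times the integral of a universal polynomial in the curvature and the
second fundamental form.

Now let $g_u$ be a smooth family of asymptotically hyperbolic metrics with the
same collar and the same $h_0$, so that $\alpha=O(x)$. Define $S(z)$ like
$S_Z(z)$, by regularizing in $s$ pointwise and then applying
$\FP\int_{x>c}$. Let $X_c=\{x\geq c\}$, and let $P$ be the projection onto
$\bigoplus\cH^k$. The following is proved in Section~\ref{sec:analysis}.

\begin{prop}\label{prop:analysis}
The following statements hold uniformly in $u$.
\begin{enumerate}
\item The determinants $\det(\Delta_k+z)$ and $S(z)$ exist and are real analytic
in $z>0$.
\item For large $z$, $\FP\Theta_{X_c}(z)\equiv\Theta(z)$ and
$\FP S_{X_c}(z)\equiv S(z)$. In the second relation the local invariant also
involves $\pa_uh$.
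\item $S(z)$ is bounded for $z\leq1$, and for each $u$ it tends to
$\Str(\alpha P)$ as $z\to0$.
\end{enumerate}
\end{prop}

In the rest of this section $R$ is large, and $g=x^{-2}(dx^2+h_0)$ on a collar
$0<x\leq2R$. The metric is arbitrary elsewhere. We write $\varepsilon_R$ for
quantities which tend to $0$ as $R\to\infty$, with $(Y,h_0,F|_Y)$ fixed.

\begin{prop}\label{prop:warped}
For such a metric, $\log T(z)\equiv\log\tau-\log T_{1/2}+e(z)$, where
$\limsup_{z\to0}|e(z)|\leq\varepsilon_R$.
\end{prop}

\subsection*{Separation of variables}
Set
$$
w_k=m-k,\qquad\nu_k=\sqrt{w_k^2+z},\qquad\ell_k=\nu_k+w_k,\qquad
b_k=\dim\cH_Y^k.
$$
On the collar, a $k$-form $\omega_T+\frac{dx}x\wedge\omega_N$ has squared norm
$$
\int\big(x^{-2w_k}\|\omega_T\|_Y^2+x^{-2w_{k-1}}\|\omega_N\|_Y^2\big)
\frac{dx}x.
$$
The de Rham complex of the collar splits into {\em harmonic modes}, built from
$\cH^*_Y$, and their orthogonal complement, which we mark by $\perp$. The latter
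is a sum over the unit coexact eigenforms $\psi$ of $\Delta^Y_j$, $0\leq j<2m$.
We write the eigenvalue as $\mu^2$.

Each $\psi$ generates a subcomplex in degrees $j$, $j+1$, $j+2$. Its nonzero
spectrum is that of two scalar operators: $\delta d$ on forms $a(x)\psi$, and
$d\delta$ on forms $x^{2w_{j+1}}\tilde a(x)\frac{dx}x\wedge d\psi$. The
solutions at energy $-z$ are
\begin{equation}\label{eq:bessel}
a=x^{w_j}Z_{\nu_j}(\mu x),\qquad\tilde a=x^{-w_{j+1}}Z_{\nu_{j+1}}(\mu x),
\end{equation}
where $Z_\nu$ is a combination of the Bessel functions $I_\nu$ and $K_\nu$. The
relative boundary condition is Dirichlet for $a$ and Neumann for $\tilde a$.

Cut $X$ at $x=R$. For a region adjacent to the cut and a $k$-form $\phi$ on $Y$,
let $\Lambda(\phi)$ be the minimum of
$$
q_z(\omega)=\|d\omega\|^2+z\|\omega\|^2
$$
over the forms on the region which pull back to $\phi$ at the cut and to $0$ at
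any other boundary. We write $\Lambda^M$ for the compact region $X_R$,
$\Lambda'$ for $R\leq x\leq2R$, and $\Lambda^c$ for $c\leq x\leq R$, where
$0\leq c\leq1$. These quadratic forms define equivalent norms on the space of
boundary values. All but $\Lambda^M$ are diagonal in the modes. For example,
$$
\Lambda^c(\psi)=R^{-2w_j}\frac{x\pa_xa}a\Big|_{x=R},\qquad
\Lambda^c(d\psi/\mu)=zR^{-2w_{j+1}}\frac{\tilde a}{x\pa_x\tilde a}\Big|_{x=R}.
$$
For $c=0$ one has $Z_\nu=I_\nu$. For $c=1$ one has $Z_\nu=I_\nu+\theta K_\nu$
with $|\theta|\leq Ce^{2\mu}$. Thus on each nonharmonic mode
\begin{equation}\label{eq:neck}
1\leq\Lambda^1/\Lambda^0\leq1+Ce^{-\mu R},\qquad
\text{uniformly in }0<z\leq1.
\end{equation}

\subsection*{Gluing}
On any of our manifolds let $\cP^k$ be the orthogonal projection of
$L^2\Lambda^k\oplus L^2\Lambda^{k+1}$ onto the graph
$\{(\sqrt z\,\omega,d\omega)\}$. Its diagonal blocks are
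$\cP^k_{11}=z(\delta d+z)^{-1}$ and $\cP^k_{22}=1-z(d\delta+z)^{-1}$. Hence
\begin{equation}\label{eq:graph}
z(\Delta_k+z)^{-1}=\cP^k_{11}-\cP^{k-1}_{22}.
\end{equation}
Write $\Theta_c$ for $\Theta_{X_c}$, and $\Theta'_c$ for the same function on
$[c,2R]\times Y$. Put
$$
\cQ_c(z)=\frac12\sum_k(-1)^k
\log\det\frac{\Lambda^M+\Lambda^c}{\Lambda'+\Lambda^c}\Big|_{k\text{-forms}}.
$$
The quotient is the operator representing one form with respect to the other.

\begin{lemma}\label{lemma:glue}
The functions $\cQ_c$ are real analytic in $z>0$, and $\cQ_c\to\cQ_0$ as
$c\to0$. The function $\Theta_c-\Theta'_c-\cQ_c$ is independent of $c\in(0,1]$.
\end{lemma}

\begin{proof}
Eliminating the boundary value at $x=2R$ expresses $\Lambda'-\Lambda^M$ as a
bounded operator composed on both sides with the off-diagonal entry of the
Dirichlet-to-Neumann matrix of $[R,2R]\times Y$. That entry decays exponentially
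in $\mu$. So the difference is of trace class, holomorphically for $z$ near
$(0,\infty)$, and the determinants are Fredholm determinants. Since $\Lambda^c$
decreases to $\Lambda^0$, we have $\cQ_c\to\cQ_0$.

Realize the variation of $c$ by a family of metrics on a fixed manifold which
change only in $E=\{x<R\}$. The boundary terms in \eqref{eq:var} are the same
for $\Theta_c$ and $\Theta'_c$. By \eqref{eq:graph},
$$
\pa_c(\Theta_c-\Theta'_c)=\frac12\sum_k(-1)^k
\Tr_E\big(\alpha(\cP^k-{\cP'}^k)\big).
$$
Each graph is the orthogonal sum of the forms which vanish at the cut and the
minimizers of $q_z$. Let $\Pi$ send a boundary value to the graph of its
minimizer on $E$. Then on $E$
$$
\cP^k-{\cP'}^k=\Pi\big((\Lambda^M+\Lambda^c)^{-1}
-(\Lambda'+\Lambda^c)^{-1}\big)\Pi^*.
$$
The first variation of a minimum gives $\pa_c\Lambda^c=\Pi^*\alpha\Pi$. So the
alternating sum above is $\pa_c\cQ_c$.
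\end{proof}

By Proposition~\ref{prop:analysis}(ii) we conclude that, for large $z$,
\begin{equation}\label{eq:split}
\Theta\equiv\Theta_1+\big(\FP\Theta'_c-\Theta'_1\big)+(\cQ_0-\cQ_1).
\end{equation}
We study the last two terms in turn.

\subsection*{The model end}
Let $\cB(c)$ be the contribution to \eqref{eq:CM} of a boundary at $x=c$. It is
a polynomial in $c^{-1}$ with $\FP\cB(c)\equiv0$. Put
$$
\chi_k=\sum_{i\leq k}(-1)^ib_i,\qquad
\ell'_k=\nu_k\coth(\nu_k\log2R)-w_k.
$$
By Gauss--Bonnet and Poincar\'e duality, $\chi_{2m}\equiv0$ and
$\chi_{k-1}\equiv-\chi_{2m-k}$. On harmonic modes, $\ell_k$ and $\ell'_k$ are
the Dirichlet-to-Neumann forms at $x=1$ of $(0,1]$ and $[1,2R]$.

\begin{lemma}\label{lemma:model}
$\FP\Theta'_c(z)$ exists and is real analytic for all $z>0$. As $z\to0$,
\begin{align*}
\FP\Theta'_c-\Theta'_1\equiv{}&-\log T_{1/2}-\cB(1)
+\frac12\sum_k(-1)^kb_k\log(\ell_k+\ell'_k)\\
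&-\frac12\sum_{k<m}(-1)^kb_k\log2w_k
+\frac12\Big(\frac{\chi_{m-1}}2-\sum_{k<m}\chi_k\Big)\log z+o(1).
\end{align*}
\end{lemma}

\begin{proof}
A harmonic mode of degree $k$ has Dirichlet determinant
$2\nu_k^{-1}\sinh(\nu_k\log\frac{2R}c)$. It also has one zero mode, whose
contribution is independent of $c$. So the harmonic modes contribute
\begin{equation}\label{eq:harm}
\frac12\sum_k(-1)^kb_k\log\frac{\ell_k+\ell'_k}{2\nu_k}
\end{equation}
to $\FP\Theta'_c-\Theta'_1$.

The cohomology class carried by such a mode has squared norm
$(\int_c^{2R}x^{2w_k-1}dx)^{-1}$. The product of this with the determinant at
$z=0$ is $2(2Rc)^{-w_k}$, and $\sum(-1)^kb_kw_k=0$. Thus \eqref{eq:CM} gives
\begin{equation}\label{eq:zero}
\Theta'_{c,\perp}(0)-\Theta'_{1,\perp}(0)=\cB(c)-\cB(1).
\end{equation}

Now fix a mode $\psi$. The characteristic functions of the two boundary problems
\eqref{eq:bessel} are cross products of Bessel functions, and are entire of
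order $\frac12$ in $z$. Normalize them to be $1$ at $z=0$. The logarithm of
their quotient is then
$$
\Phi_j(c\mu,z)+\Phi_j^I(2R\mu,z)+\rho(\mu,c,z),\qquad
\Phi_j(v,z)=\log\frac{vK_{\nu_j}(v)}{(w_{j+1}-v\pa_v)K_{\nu_{j+1}}(v)}.
$$
Here $\Phi^I_j$ is the analogous expression in $I_\nu$, and $\rho$ comes from
the subdominant terms of the cross products. All three terms vanish at $z=0$, by
the recurrence $(w-v\pa_v)K_w=vK_{w+1}$ and its analogue for $I_w$. The term
$\rho$ is exponentially small in $\mu$, uniformly in $c\leq1$, and tends to $0$
with $c$.

As $v\to\infty$, Hankel's expansions show that $\Phi_j$ and $\Phi_j^I$ have
expansions in powers of $1/v$. The coefficients are polynomials in $z$ which
vanish at $0$. Subtract the terms up to order $v^{-2m}$, cut off near $v=0$, and
call the results $\tilde\Phi_j$ and $\tilde\Phi^I_j$. Then
\begin{multline*}
\Theta'_{c,\perp}(z)-\Theta'_{c,\perp}(0)\\
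=\frac12\sum_j(-1)^j\sum_\mu
\big(\tilde\Phi_j(c\mu,z)+\tilde\Phi_j^I(2R\mu,z)+\rho\big)+p(c,z),
\end{multline*}
where $p$ is a polynomial in $z$ of bounded degree with $p(c,0)=0$. Indeed, a
high enough $z$-derivative of the left side, and of the double sum, is the same
convergent sum over eigenvalues.

For fixed $z>0$ and $v\to0$ we have, for some $\varsigma>0$,
\begin{gather*}
\tilde\Phi_j=A_j\log v+C_j+O(v^\varsigma),\qquad A_j=1-\nu_j+\nu_{j+1},\\
C_j=\gamma_j-\gamma_{j+1}-\log\ell_{j+1},\qquad
\gamma_j=\log\big(2^{\nu_j}\Gamma(\nu_j)\big).
\end{gather*}
Let $\zeta^Y_j(s)=\sum\mu^{-2s}$, summed over the coexact $j$-modes, and let
$D_j=-(\zeta_j^Y)'(0)$. The sum $\sum_\mu\tilde\Phi_j(c\mu,z)$ is the inverse
Mellin transform of $\zeta_j^Y(\kappa/2)$ times the Mellin transform of
$\tilde\Phi_j$. The latter decays rapidly in vertical strips, and has polar part
$-A_j\kappa^{-2}+C_j\kappa^{-1}$ at $0$. Shifting the contour past $0$ gives an
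expansion in $c$ with
$$
\FP\sum_\mu\tilde\Phi_j(c\mu,z)=\tfrac12A_jD_j+C_j\zeta^Y_j(0).
$$
For large $z$, $\Theta'_c(z)$ has an expansion in $c$, by
Lemma~\ref{lemma:glue} and Proposition~\ref{prop:analysis}(ii). Hence so do the
coefficients of $p$. This proves existence and analyticity. Moreover
$\FP p(c,z)$ and the sum of the $\tilde\Phi^I_j$ tend to $0$ with $z$.

As $z\to0$, $A_j$ tends to $0$ for $j<m$ and to $2$ for $j\geq m$. Since
$D_j=D_{2m-1-j}$, the terms $A_jD_j$ contribute
$$
\frac12\sum_{j\geq m}(-1)^jD_j=-\frac12\sum_{j<m}(-1)^jD_j=-\log T_{1/2}.
$$

Next, $(-1)^j\zeta_j^Y(0)\equiv-\chi_j$. Sum by parts, and include the
denominators in \eqref{eq:harm}. The remaining terms become, modulo local ones,
$$
\frac12\sum_{k=1}^{2m}\chi_{k-1}\log\ell_k
-\frac12\sum_k(-1)^kb_k\log\big(2^{\nu_k}\Gamma(\nu_k+1)\big).
$$
Since $\ell_k\ell_{2m-k}=z$, the first sum is
$$
\equiv\sum_{k<m}(\chi_{k-1}+\chi_k)\log2w_k
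+\Big(\frac{\chi_{m-1}}2-\sum_{k<m}\chi_k\Big)\log z+o(1).
$$
The second sum tends to $2\sum_{k<m}\chi_k\log2w_k$. Together with
\eqref{eq:zero}, this gives the formula.
\end{proof}

\subsection*{The harmonic modes}
For $\phi\in\cH^k_Y$ let $\cN_k(z)(\phi)$ be the minimum of $q_z$ over the forms
on $X_1$ with boundary value $\phi$. Put $r_k=\dim L^k$, and let
$\tau_{X_1}$ be as in \eqref{eq:CM}.

\begin{lemma}\label{lemma:harmonic}
The isomorphisms \eqref{eq:hodge} hold. Up to errors bounded by
$\varepsilon_R+o(1)$ as $z\to0$,
\begin{align*}
\cQ_0-\cQ_1={}&\log\frac\tau{\tau_{X_1}}
-\frac12\sum_k(-1)^kb_k\log(\ell_k+\ell'_k)
+\frac12\sum_{k<m}(-1)^kb_k\log2w_k\\
&+\frac12\Big(\frac{(-1)^mr_m}2+\sum_{k>m}(-1)^kr_k\Big)\log z.
\end{align*}
\end{lemma}

\begin{proof}
Adding a nonnegative form to both $\Lambda^0_\perp$ and $\Lambda^1_\perp$ can
only decrease the determinant of their quotient. So by \eqref{eq:neck} we may
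replace $\Lambda_\perp^0$ by $\Lambda^1_\perp$ in $\cQ_0$. The error is at most
$C\sum_\mu e^{-\mu R}=\varepsilon_R$, uniformly in $z\leq1$ and whatever the
interior is.

After this replacement, $\Lambda^0$ and $\Lambda^1$ differ only on harmonic
modes. Introduce the harmonic component at $x=1$ as an extra variable, and apply
Schur's determinant formula in both orders. This gives
$$
\det\frac{\Lambda^M+\Lambda^0}{\Lambda^M+\Lambda^1}=C\det(\cN_k+\ell_k),\qquad
\det\frac{\Lambda'+\Lambda^0}{\Lambda'+\Lambda^1}=C(\ell'_k+\ell_k)^{b_k},
$$
with the same $C$ in both formulas.

Since $d$ has closed range on $X_1$, the matrix $\cN_k(z)$ is analytic near
$z=0$. Let $\|\cdot\|_1$ be the $L^2$ norm on $H^*(X_1,\pa X_1)$. Then
$\cN_k(0)(\phi)=\|\pa\phi\|_1^2$, a form whose kernel is $L^k$. For
$\phi\in L^k$, the derivative $\dot\cN_k(0)(\phi)$ is the least squared norm of
a closed extension of $\phi$. Also $\ell_k\to2w_k$ for $k<m$, $\ell_m=\sqrt z$,
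and $\ell_k\sim z/(2|w_k|)$ for $k>m$. Hence $\det(\cN_k+\ell_k)$ is asymptotic
to
\begin{equation}\label{eq:N}
\begin{cases}
\det(\cN_k(0)+2w_k),&k<m,\\
z^{r_m/2}\,{\det}'\cN_m(0),&k=m,\\
z^{r_k}\,{\det}'\cN_k(0)\,\det_{L^k}\big(\dot\cN_k(0)+\frac1{2|w_k|}\big),&k>m.
\end{cases}
\end{equation}

We now interpret these determinants. Let $\xi$ be a class in the $k$th group on
the right of \eqref{eq:hodge}. Represent it by a closed form $\omega$ which on
the collar is the pull-back of some $\phi\in\cH^k_Y$, with $\phi=0$ if
$k\leq m$. Then $\omega\in L^2$, and
$$
\|P\omega\|^2=\lim_{z\to0}\min_\eta\big(\|\omega+d\eta\|^2+z\|\eta\|^2\big).
$$
By \eqref{eq:neck}, replacing $\Lambda^0_\perp$ by $\Lambda^1_\perp$ changes
this by a factor $1+\varepsilon_R$. After that replacement it equals
\begin{gather*}
\min_{\psi\in\cH^{k-1}_Y}
\big(\|\xi+\pa\psi\|_1^2+2w_{k-1}\|\psi\|^2\big)\qquad(k\leq m),\\
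\min\big\{\|\omega'\|_{X_1}^2:\ d\omega'=0,\ [\omega']=\xi,\
\omega'|_{\pa X_1}=\phi\big\}+\frac{\|\phi\|^2}{2|w_k|}\qquad(k>m).
\end{gather*}
In particular $\xi\mapsto P\omega$ is well defined and injective.

This map is also onto. If $k\leq m$ and $\omega\in\cH^k$, then
$\eta=\int_0^x\omega_N\,dx'/x'$ is in $L^2$ by Hardy's inequality, as
$w_{k-1}>0$. The form $\omega_T-d_Y\eta$ is independent of $x$. It tends weakly
to $0$ along a sequence $x\to0$, as $w_k\geq0$. So $\omega=d\eta$ near $Y$, and
$\omega$ is $L^2$-cohomologous to a compactly supported form. For $k>m$,
surjectivity follows by duality and counting dimensions. This proves
\eqref{eq:hodge}.

Let $G_k$ and $G^1_k$ be the Gram determinants entering $\tau$ and $\tau_{X_1}$.
The two formulas for the norm, together with \eqref{eq:les}, show that up to
factors $1+\varepsilon_R$
$$
\frac{G_k^1}{G_k}=\det\Big(1+\frac{\cN_{k-1}(0)}{2w_{k-1}}\Big)\ \ (k\leq m),
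\qquad
\frac{G^1_k}{G_k}=\frac{{\det}'\cN_{k-1}(0)}
{\det_{L^k}\big(\dot\cN_k(0)+\frac1{2|w_k|}\big)}\ \ (k>m).
$$
Inserting this in the alternating product of \eqref{eq:N} proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:warped}]
All terms of \eqref{eq:split} are real analytic, so the relation holds for every
$z>0$. Apply \eqref{eq:CM} to $\Theta_1$, and add the formulas of the last two
lemmas. The terms with $\cB(1)$, $\tau_{X_1}$, $\ell_k+\ell'_k$ and $\log2w_k$
cancel, leaving $\log\tau-\log T_{1/2}$.

It remains to check that the coefficient of $\log z$ in $\log T(z)$ is local.
For $k>m$, \eqref{eq:les} gives
$\dim\cH^k-\dim H^k(\bX,Y)=r_k+r_{k-1}-b_{k-1}$. So twice that coefficient is
$$
-(-1)^m\big(m+\tfrac12\big)r_m+\sum_{k\geq m}(-1)^k(k+1)b_k
+\tfrac12\chi_{m-1}-\sum_{k<m}\chi_k.
$$
By duality, $2r_m=b_m$, $(-1)^mb_m\equiv-2\chi_{m-1}$, and
$$
\sum_{k>m}(-1)^k(k+1)b_k=(m+1)\chi_{m-1}+\sum_{k<m}\chi_k.
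$$
The total is therefore $\equiv0$.
\end{proof}

\section{General asymptotically hyperbolic spaces}\label{sec:general}
Let $g$ be as in the introduction. Choose a metric $g_R$ of the kind treated in
Section~\ref{sec:warped}, with the same $h_0$ and the same coordinate $x$ near
$Y$. This is possible for every $R$, by stretching the inner part of the collar.
Put $g_u=(1-u)g_R+ug$. These metrics are uniformly equivalent, so they have the
same reduced $L^2$ cohomology, and \eqref{eq:hodge} holds for all of them. The
usual variation formula for the $L^2$ metric on cohomology gives
\begin{equation}\label{eq:tauvar}
\pa_u\log\tau=\tfrac12\Str(\alpha P).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply \eqref{eq:var} to $X_c$, integrate in $u$, and take the finite part in
$c$. The finite part of the boundary term is a local invariant of order $2m$ in
$h_u=h_0+u(h-h_0)$ and $\pa_uh_u$. It is polynomial in $u$, so its integral is a
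local invariant of $h$. The same is true of the local terms in
Proposition~\ref{prop:analysis}(ii). Thus
$$
\Theta(g;z)-\Theta(g_R;z)\equiv\frac12\int_0^1S(g_u;z)\,du
$$
for large $z$, and hence for all $z>0$.

By Proposition~\ref{prop:analysis}(iii) and \eqref{eq:tauvar}, the right side
tends to $\log\tau(g)-\log\tau(g_R)$ as $z\to0$. Let $I_z$ be the sum of the
local invariant in this relation and the one in Proposition~\ref{prop:warped}.
It does not depend on $R$. All limit points as $z\to0$ of the expression on the
left of \eqref{eq:main} lie within $\varepsilon_R$ of the right side. Now let
$R\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
For a Poincar\'e--Einstein metric, $h$ is the sum of a smooth family, a term
$x^{2m}\log x\,\mathcal O$ with $\mathcal O$ trace free, and a conormal error
$O(x^{2m+1/2})$, see \cite{CDLS,FG}. At the end of Section~\ref{sec:analysis} we
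check that such terms do not affect the proof. The tensors $\pa_x^ih(0)$ with
$i<2m$, and the trace of the coefficient of $x^{2m}$, are local expressions in
$h_0$ \cite{FG}. An invariant of order $2m$ contains that last coefficient only
through its trace. This gives the first two assertions.

If $n=3$, it follows that $\int_YI_z\,dh_0=c(z)\chi(Y)$. On $\HH^3$ the heat
kernels are $O(t^{-1/2})$ for large $t$. So the constant density defining
$\log T(z)$ there converges as $z\to0$. Since $\chi(\mathbb S^2)\neq0$,
\eqref{eq:main} for $\HH^3$ shows that $c(z)$ converges.
\end{proof}

\section{Analysis}\label{sec:analysis}
It remains to prove Proposition~\ref{prop:analysis}. For $p=(\ep,y)$ near $Y$,
take normal coordinates for $h_0$ at $y$, trivialize $F$, and dilate by $1/\ep$.
A half-ball of fixed radius $\rho$ about $(0,y)$ becomes the half-ball $U$ of
radius $\rho/\ep$ in the upper half-space $\HH^n$, and $p$ becomes $o=(1,0)$. In
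the new coordinates the metric is $x^{-2}(dx^2+h(\ep x,\ep y))$. Put
$$
r=(1+x^2+|y|^2)^{1/2}\leq Ce^{d(o,\cdot)}.
$$
The rescaled metric has a Taylor expansion in $\ep$ about the hyperbolic metric.
The $j$th coefficient is $O(r^j)$, and the remainder after the $N$th term is
$O((\ep r)^{N+1})$. The same bounds hold for covariant derivatives.

\subsection*{Large $z$}
Gaussian decay beats every power of $r$. So Duhamel's formula and the Gaussian
bounds for bounded geometry give the following standard expansions.
\begin{itemize}
\item The kernel $e^{-t\Delta}(\cdot,p)$ has an expansion in $\ep$ to any order
$N$, with any weight $r^a$. For $t\geq1$ the coefficients and the remainder are
$O(e^{Ct})$, with $C=C(N,a)$.
\item On the diagonal, the coefficients and remainders of the small time
asymptotics have such expansions too.
\item The coefficient of $\ep^j$ in a scalar density is a universal polynomial
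of order $j$ in the jet of $h$. It is invariant under $O(2m)$, so it is a local
invariant.
\end{itemize}
Hence for large $z$ the densities defining $\det(\Delta_k+z)$ and $S(z)$ have
expansions in $x$ beyond order $2m$. The parts of these densities coming from
$t\leq1$ have such expansions for every $z$, and are entire in $z$.

For $X_c$, rescale with $\ep=c$. The heat kernels of $X_c$ and $X$ differ at
$(x,0)$, $x\geq1$, by a term which is Gaussian in $\log x$ and has an expansion
in $c$ of the same kind. Integrate this difference over $x\geq1$ and in $t$. For
large $z$ the result has the form $c^{-2m}\int_Yf(c,y,z)\,dh_0$, where $f$ has
an expansion in $c$ beyond order $2m$ with local coefficients. This proves (ii).

\subsection*{Weighted estimates}
For small $z$ we use the projections $\cP=\cP^k$ of \eqref{eq:graph}.

\begin{lemma}\label{lemma:weight}
On $\HH^n$, $\cP$ is bounded on $r^aL^2$ for $|a|<m$, uniformly in $z>0$. For
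$z$ in a compact subset of $(0,\infty)$ it is uniformly bounded on $r^aL^2$ for
$|a|<m+\varsigma$, with some $\varsigma>0$.
\end{lemma}

\begin{proof}
Take the Fourier transform in $y$. Then $\cP$ becomes multiplication by the
projection $\cP(\xi)$ onto the graph of $d(\xi)=dx\wedge\pa_x+i\xi\wedge$,
acting on a weighted $L^2$ space of forms on $\RR^+$. A matrix $A\in GL(2m)$
acts boundedly on this space, and carries the graph of $d(\xi)$ to that of
$d(A\xi)$. The projection onto the image of a closed subspace under $A$ depends
smoothly on $A$ near the identity, with bounds independent of the subspace.
Therefore
$$
\|\pa_\xi^\gamma\cP(\xi)\|\leq C_\gamma|\xi|^{-|\gamma|},\qquad
\text{uniformly in }z.
$$
By the usual dyadic decomposition, the operator valued kernel of $\cP$ is
$O(|y-y'|^{-2m})$.

Let $H$ and $H'$ be half-spaces at a large distance $D$. An isometry takes them
to half-balls of radius comparable to $e^{-D/2}$, with centers on the boundary
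at unit distance. Since $\cP$ commutes with isometries, the kernel bound gives
$$
\|1_H\cP1_{H'}\|\leq Ce^{-mD}.
$$
So the block of $\cP$ between the shells $r\sim2^i$ and $r\sim2^j$ has norm
$O(2^{-m|i-j|})$. Schur's test gives the first claim.

For $z$ in a compact set, Agmon's estimate shows that the kernel of
$(\Delta+z)^{-1}$, times $e^{\varsigma d}$, is square integrable away from its
pole. Its pointwise norm depends only on the distance $d$. By local elliptic
estimates, the kernel and its derivatives are $O(e^{-(m+\varsigma)d})$. The same
then holds for the kernel of $\cP$. Thus the Hilbert--Schmidt norm of
$1_H\cP1_{H'}$ is $O(e^{-(m+\varsigma)D})$, and the second claim follows.
\end{proof}

\begin{lemma}\label{lemma:expand}
The diagonal kernel $\mathcal K_z(p)=z(\Delta+z)^{-1}e^{-\Delta}(p,p)$ has an
expansion in powers of $x$. The coefficients are bounded and the remainder is
$O(x^{2m-1/2})$, uniformly in $z>0$. For $z$ in a compact subset of
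$(0,\infty)$, the expansion holds with remainder $O(x^{2m+\varsigma})$ for some
$\varsigma>0$.
\end{lemma}

\begin{proof}
Take $a=m-\frac14$ in the first case, and $a$ slightly larger than $m$ in the
second. Write $2a=N+\theta$, with $N$ an integer and $0<\theta<1$.

By \eqref{eq:graph} and polarization, it suffices to expand
$\langle\cP_Xf,f\rangle$ up to $O(\ep^{2a})$. Here $f$ is $e^{-\Delta/2}$
applied to a delta section at $p$, placed in one of the two summands. We may cut
$f$ off to $U$ with an error $O(\ep^\infty)$. It has a full expansion in $\ep$,
in $L^2$ with any weight $r^b$.

Let $\sigma$ be the hyperbolic reflection in $\pa U$. Extend the rescaled metric
from $U$ to a $\sigma$-invariant measurable metric on $\HH^n$. Its inner product
is $\langle(1+\beta)\cdot,\cdot\rangle$, where $|\beta|\leq C\rho$, and
\begin{equation}\label{eq:beta}
\Big|\beta-\sum_{1\leq i\leq l}\ep^i\beta_i\Big|\leq C(\ep r)^{l+\theta},
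\qquad|\beta_i|\leq Cr^i.
\end{equation}
This is Taylor's formula where $\ep r\leq\rho$, and is trivial elsewhere. The
graph does not depend on the metric, so the new projection is
$$
\cP^\beta=(1+\cP\beta)^{-1}\cP(1+\beta).
$$
If $\rho$ is small, Lemma~\ref{lemma:weight} and the Neumann series show that
$(1+\cP\beta)^{-1}$ and $\cP^\beta$ are uniformly bounded on $r^{\pm a}L^2$.

We first compare $\cP_X$ with $\cP^\beta$. The number $\langle\cP_Xf,f\rangle$
is the supremum of $2\re\langle v,f\rangle-\|v\|^2$ over $v$ in the graph. Odd
forms on $\HH^n$ restrict to forms on $U$ which extend by zero to $X$. Forms on
$X$ restrict to forms on $U$ which extend evenly to $\HH^n$. Therefore
$$
\langle\cP^\beta(f-\sigma^*f),f\rangle\leq\langle\cP_Xf,f\rangle
\leq\langle\cP^\beta(f+\sigma^*f),f\rangle.
$$
Since $r\circ\sigma\geq\rho^2\ep^{-2}/r$ on $U$,
$$
|\langle\cP^\beta\sigma^*f,f\rangle|\leq C\|r^{-a}\sigma^*f\|\,\|r^af\|
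\leq C\ep^{2a}.
$$

It remains to expand $v=\cP^\beta f$, which solves
$(1+\cP\beta)v=\cP(1+\beta)f$. Solve this equation formally in powers of $\ep$.
By Lemma~\ref{lemma:weight}, the coefficients satisfy $\|r^{a-j}v_j\|\leq C$ for
$j\leq N$. Now use \eqref{eq:beta} with $l=N-j$ on the $j$th term. It shows that
$\sum_{j\leq N}\ep^jv_j$ solves the equation up to an error $O(\ep^{2a})$ in the
norm $\|r^{-a}\cdot\|$. Inverting $1+\cP\beta$ in this norm and pairing with $f$
completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:analysis}(i) and (iii)]
Write
$$
(\Delta+z)^{-1}=\int_0^1e^{-t(\Delta+z)}\,dt+e^{-z}(\Delta+z)^{-1}e^{-\Delta}.
$$
The first term was treated above. Recall that $dg$ is a smooth multiple of
$x^{-2m-1}dx\,dh_0$. So the second part of Lemma~\ref{lemma:expand} gives the
existence of $S(z)$ for all $z>0$. Integrating the trace of the resolvent in
$z$, starting from a large value, gives the existence of the determinants.

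For analyticity, let $x^{-2m-1}\Psi(x,z)\,dx$ be the integral over $Y$ of one of
the densities coming from the second term. The function $\Psi$ is holomorphic in
$\re z>0$, and bounded locally in $z$, uniformly in $x$. Put
$(J\Psi)(x)=\Psi(x/2)$ and
$$
\tilde\Psi=\prod_{j=0}^{2m}(J-2^{-j})\Psi.
$$
Then $\tilde\Psi=O(x^{2m+\varsigma})$ on compact real intervals. By the two
constants theorem, $\tilde\Psi=O(x^{2m+\varsigma/2})$ on a complex neighborhood
of any $z>0$. Modulo entire functions of $\kappa$, the Mellin transform
$\int_0^{x_0}x^{\kappa-2m-1}\tilde\Psi\,dx$ is that of $\Psi$ multiplied by
$\prod_j(2^{\kappa-2m}-2^{-j})$. So the Laurent coefficients at $\kappa=0$ of
the Mellin transform of $\Psi$ are holomorphic in $z$. The constant one is the
finite part. This proves (i).

For (iii), the first term contributes $O(z)$ to $S(z)$. Since $\alpha=O(x)$, the
first part of Lemma~\ref{lemma:expand} gives an expansion of the supertrace of
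$\alpha\mathcal K_z$ with remainder $O(x^{2m+1/2})$, uniformly in $z$. Hence
$S(z)$ is bounded. By the spectral theorem, $\mathcal K_z(p)\to P(p,p)$ at every
point. The uniform expansion then forces the coefficients, and so the finite
parts, to converge. By \eqref{eq:hodge}, whose proof did not use (iii), $P$ has
finite rank. So the limiting finite part is the convergent integral
$\Str(\alpha P)$.
\end{proof}

Finally, suppose that $h$ also contains a trace free term
$x^{2m}\log x\,\mathcal O$ and a conormal error $O(x^{2m+1/2})$. The expansions
above are unchanged below order $2m$, and their remainders are still of order
higher than $2m$ wherever this was claimed. At order $2m$ they acquire multiples
of $\ep^{2m}$ and $\ep^{2m}\log\ep$ which are linear in $\mathcal O(y)$ or in
$\pa_u\mathcal O(y)$. In a scalar density, including the boundary integrand of
\eqref{eq:var}, such terms are $O(2m)$-invariant. They are therefore multiples
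of the trace, and vanish. This is what was needed for
Corollary~\ref{cor:main}.

\begin{thebibliography}{99}
\bibitem{Albin} P.~Albin, \emph{A renormalized index theorem for some complete
asymptotically regular metrics: the Gauss--Bonnet theorem}, Adv. Math. 213
(2007).
\bibitem{ARS} P.~Albin, F.~Rochon and D.~Sher, \emph{Resolvent, heat kernel, and
torsion under degeneration to fibered cusps}, Mem. Amer. Math. Soc. 269 (2021).
\bibitem{Branson} T.~Branson, \emph{$Q$-curvature and spectral invariants},
Rend. Circ. Mat. Palermo (2) Suppl. 75 (2005).
\bibitem{BM1} J.~Br\"uning and X.~Ma, \emph{An anomaly formula for Ray--Singer
metrics on manifolds with boundary}, Geom. Funct. Anal. 16 (2006).
\bibitem{BM2} J.~Br\"uning and X.~Ma, \emph{On the gluing formula for the
analytic torsion}, Math. Z. 273 (2013).
\bibitem{BFK} D.~Burghelea, L.~Friedlander and T.~Kappeler,
\emph{Meyer--Vietoris type formula for determinants of elliptic differential
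operators}, J. Funct. Anal. 107 (1992).
\bibitem{Carron} G.~Carron, \emph{D\'eterminant relatif et la fonction Xi},
Amer. J. Math. 124 (2002).
\bibitem{Cheeger} J.~Cheeger, \emph{Analytic torsion and the heat equation},
Ann. of Math. 109 (1979).
\bibitem{CDLS} P.~Chru\'sciel, E.~Delay, J.~M. Lee and D.~Skinner,
\emph{Boundary regularity of conformally compact Einstein metrics},
J. Differential Geom. 69 (2005).
\bibitem{FG} C.~Fefferman and C.~R. Graham, \emph{The ambient metric}, Ann. of
Math. Studies 178, Princeton, 2012.
\bibitem{GMP} C.~Guillarmou, S.~Moroianu and J.~Park, \emph{Eta invariant and
Selberg zeta function of odd type over convex co-compact hyperbolic manifolds},
Adv. Math. 225 (2010).
\bibitem{Hassell} A.~Hassell, \emph{Analytic surgery and analytic torsion},
Comm. Anal. Geom. 6 (1998).
\bibitem{Lee} H.~Lee, \emph{Regularized Ray--Singer analytic torsion on odd
dimensional convex-cocompact hyperbolic manifolds}, arXiv:2611.20716.
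\bibitem{Ludwig} U.~Ludwig, \emph{An extension of a theorem by Cheeger and
M\"uller to spaces with isolated conical singularities}, Duke Math. J. 169
(2020).
\bibitem{Mazzeo} R.~Mazzeo, \emph{The Hodge cohomology of a conformally compact
metric}, J. Differential Geom. 28 (1988).
\bibitem{MT} A.~McIntyre and L.~Takhtajan, \emph{Holomorphic factorization of
determinants of Laplacians on Riemann surfaces and a higher genus generalization
of Kronecker's first limit formula}, Geom. Funct. Anal. 16 (2006).
\bibitem{Muller} W.~M\"uller, \emph{Analytic torsion and $R$-torsion of
Riemannian manifolds}, Adv. Math. 28 (1978).
\bibitem{MV} W.~M\"uller and B.~Vertman, \emph{The metric anomaly of analytic
torsion on manifolds with conical singularities}, Comm. Partial Differential
Equations 39 (2014).
\bibitem{RS} D.~B. Ray and I.~M. Singer, \emph{$R$-torsion and the Laplacian on
Riemannian manifolds}, Adv. Math. 7 (1971).
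\bibitem{Vasy} A.~Vasy, \emph{Analytic continuation and high energy estimates
for the resolvent of the Laplacian on forms on asymptotically hyperbolic
spaces}, Adv. Math. 306 (2017).
\bibitem{Yeganefar} N.~Yeganefar, \emph{Sur la $L^2$-cohomologie des
vari\'et\'es \`a courbure n\'egative}, Duke Math. J. 122 (2004).
\end{thebibliography}
\end{document}
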